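\documentclass{article}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fpbar}{\overline{\mathbb{F}}_p}
\newcommand{\Wex}{W^{\mathrm{explicit}}}
\newcommand{\tp}{\mathrm{top}}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sq}{sq}
\DeclareMathOperator{\diag}{diag}

\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{theorem}[equation]{Theorem}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title{Counterexamples to Herzig's Serre weight conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

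\begin{document}
\maketitle

\begin{abstract}
We disprove Herzig's conjecture on the Serre weights of tame mod $p$ Galois representations. For every even $n\geq10$ and every prime $p\geq2n+5$ we construct an irreducible odd representation $G_{\Q}\to\GL_n(\fpbar)$, tame at $p$, which is modular of a regular weight outside the predicted set $W^{?}$. On definite unitary groups, weight elimination fails in the same way for $\GL_n(\Q_{p^f})$ whenever $(n-2)f\geq3$. We also repair the recipe: replacing a projective cover by a tilting module turns it into the recipe of Bhatt, Gee and Kisin.
\end{abstract}

Let $K$ be the unramified extension of $\Q_p$ of degree $f$, with residue field $\F_q$, and let $\tau$ be the restriction to inertia of a semisimple representation $\bar\rho:G_K\to\GL_n(\fpbar)$. To $\tau$ one attaches a Deligne--Lusztig representation $V(\tau)$ of $\GL_n(\F_q)$. Applying a reflection operator to the constituents of its reduction modulo $p$ gives a set $W^{?}(\tau)$ of regular Serre weights. Herzig conjectured that if $\bar r:G_{\Q}\to\GL_n(\fpbar)$ is irreducible, odd and tame at $p$, then the regular weights in which $\bar r$ occurs in the cohomology of congruence subgroups of $\SL_n(\Z)$ of level prime to $p$ are exactly the elements of $W^{?}(\bar r|_{I_p})$ \cite[Conjecture 1.1]{Her09}. The recipe was extended to unramified groups in \cite{GHS}. Weight elimination is the assertion that every regular modular weight belongs to $W^{?}(\tau)$. This prediction is the starting point of \cite{Enn}.

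Herzig's conjecture has no genericity hypothesis, but in higher rank the theorems towards it do. For definite unitary groups and generic $\tau$, weight elimination was established in increasing generality in \cite{EGH13,Enn,LLHL}, and the full weight set was determined in \cite{LLHLM} under a stronger genericity condition. Without genericity, Bartlett, Le Hung and Levin \cite{BLL} describe the weights for $n=3$ in terms of Breuil--M\'ezard cycles. Bhatt, Gee and Kisin \cite{BGK} prove for all $n$ and $\tau$ that the weights admitting a crystalline lift lie in a set $\Wex(\tau)$, and that $\Wex(\tau)=W^{?}(\tau)$ when $\tau$ is generic. As far as we know, it has remained open whether $W^{?}(\tau)$ is correct in general.

We show that it is not. Our main local result (Theorem \ref{thm:main}) produces, whenever $(n-2)f\geq2$, an irreducible $\bar\rho$ and a regular weight which has an explicit crystalline lift but does not lie in $W^{?}(\tau)$. One example with $K=\Q_p$ and $n=5$ is
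\begin{equation*}
\bar\rho=\Ind\,\omega_5^{1+p+p^2-p^3},\qquad F(p-3,p-3,-1,-1,-2).
\end{equation*}
When $(n-2)f\geq3$ we prove that such a weight is modular on definite unitary groups (Theorem \ref{thm:unitary}). A self-dual variant disproves Herzig's original conjecture over $\Q$ in every even dimension $n\geq10$ (Theorem \ref{thm:Q}). The examples exist for all $p\geq2n+5$, so the failure is not a small prime phenomenon. In the positive direction, Theorem \ref{thm:repair} describes the regular weights in $\Wex(\tau)$ in terms of $V(\tau)$ for every $\tau$, and shows that $W^{?}(\tau)\subseteq\Wex(\tau)$.

The mechanism is as follows. The set $\Wex(\tau)$ is governed by projective modules for the Frobenius kernel, and $W^{?}(\tau)$ by projective modules for the finite group. It has been known since the work of Chastkofsky \cite{Cha81} and Jantzen \cite{Jan81} how the former break up on restriction to the finite group. We find cases in which the extra summands account for every map to the reduction of $V(\tau)$. Section \ref{sec:prelim} turns this into a numerical criterion, Section \ref{sec:missing} constructs the examples, and Section \ref{sec:applications} globalizes them.

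\subsection*{Notation}

Throughout, $n\geq2$ and $p\geq2n+5$ is prime. We write $\omega_d$ for the fundamental character of niveau $d$ and $x\mapsto\tilde x$ for the Teichm\"uller lift. The cyclotomic character has Hodge--Tate weight $1$. Thus a crystalline character of $G_{\Q_{p^d}}$ with weight $h_t$ at the $t$th power of Frobenius reduces to $\omega_d^{\sum h_tp^t}$ on inertia. The Galois representations of \cite{BLGG} and \cite{BGK} are dual to ours.

Let $G=\prod_{j\in\Z/f}\GL_n$ over $\fpbar$, with the Frobenius map $\varphi(g)_{j+1}=g_j^{(p)}$. Its group of fixed points is $\Gamma=\GL_n(\F_q)$. Let $X=(\Z^n)^f$ be the character group of the diagonal torus, $W$ the Weyl group and $w_0$ its longest element. Then $\varphi$ acts on $X$ by $(\varphi\xi)_j=p\xi_{j+1}$. We write $\xi^+$ for the dominant element of $W\xi$ and $\leq$ for the dominance order, and we put $\eta=(n-1,\ldots,1,0)_j$.

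The \emph{gaps} of $\xi\in X$ are the differences of consecutive entries of the $\xi_j$, and $h_j(\xi)$ is the first entry of $\xi_j$ minus the last. Let $X_1$ be the set of weights with all gaps in $[0,p-1]$. A weight is \emph{small} if all its gaps are $0$ or $1$. We say that $\xi$ and $\xi'$ are \emph{linked} if $\xi'\in W\xi+pX$. The order $\uparrow$ is generated by $s\xi\uparrow\xi$ whenever $s$ is a reflection in the $p$-dilated affine Weyl group and $s\xi\leq\xi$. Neither of these notions involves a shift by $\eta$.

For dominant $\lambda$ we write $L(\lambda)$, $H^0(\lambda)$ and $T(\lambda)$ for the simple, dual Weyl and indecomposable tilting $G$-modules of highest weight $\lambda$, and we put $\St=L((p-1)\eta)$. If $\zeta$ is small then $h_j(\zeta+\eta)\leq2n-2<p$, so $L(\zeta)=T(\zeta)$. The pullback of a module $N$ along $\varphi$ is $N^\varphi$. The Serre weights are the representations $F(\lambda)=L(\lambda)|_\Gamma$ with $\lambda\in X_1$. Two of them are isomorphic exactly when their highest weights differ by an element of $(\varphi-1)X^W$.

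\section{Preliminaries and Herzig's recipe}\label{sec:prelim}

A maximal torus of $\Gamma$ has the form $S=\prod_i\F_{q^{n_i}}^\times$ with $\sum n_i=n$. For a character $\theta:(x_i)\mapsto\prod\tilde x_i^{m_i}$ of $S$, put
\begin{equation*}
\tau(S,\theta)=\bigoplus_i\bigoplus_{r=0}^{n_i-1}\omega_{n_if}^{q^rm_i}.
\end{equation*}
Let $R(S,\theta)$ be the Deligne--Lusztig virtual representation, with the sign that makes its degree positive. The pair $(S,\theta)$ is \emph{maximally split} if for each $i$ the $n_i$ characters $\omega_{n_if}^{q^rm_i}$ are distinct. Every $\tau$ comes from such a pair, and $V(\tau)$ is by definition $R(S,\theta)$ for that pair. It is a genuine representation, parabolically induced from a cuspidal one, and we write $\overline V(\tau)$ for the reduction of a lattice in it. For an arbitrary pair, every irreducible constituent of $R(S,\theta)$ occurs in $V(\tau(S,\theta))$, because each Lusztig series of $\GL_n(\F_q)$ is a single Harish-Chandra series \cite{Gre55}.

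We conjugate $S$ into the diagonal torus of $G$, so that each $\xi\in X$ \emph{restricts} to a character of $S$. When $S=\F_{q^n}^\times$ we do this explicitly. Write $\xi$ as a cyclic word $(\xi(t))_{t\in\Z/nf}$ with $\xi_j=(\xi(j),\xi(j+f),\ldots)$ for $0\leq j<f$. Then $\xi$ restricts to $x\mapsto\tilde x^{\sum\xi(t)p^t}$. For general $S$ we use this rule in each block.

For $\mu\in X_1$ put $\mu^\flat=(p-1)\eta+w_0\mu$. The map $\mu\mapsto\mu^\flat$ is a bijection of $X_1$.

\begin{definition}\label{def:sets}
The weight $F(\lambda)$ is \emph{regular} if $\lambda+\eta\in X_1$. The set $W^{?}(\tau)$ consists of the regular weights $F(\lambda)$ such that $F(\mu'^\flat)$ is a constituent of $\overline V(\tau)$ for some $\mu'\in X_1$ congruent to $\lambda+\eta$ modulo $(\varphi-1)X$.

The set $\Wex(\tau)$ consists of the weights $F(\lambda)$ such that $\tau\cong\tau(S,\theta)$ for some pair $(S,\theta)$ in which $\theta$ is the restriction of a weight $\xi$ with $\xi^+\uparrow\lambda+\eta$.
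\end{definition}

For $f=1$ the first set is that of \cite[\S6.3]{Her09}, since Herzig's operator sends $F(\kappa)$ to the regular weight whose highest weight is congruent to $w_0(\kappa-(p-1)\eta)-\eta$ modulo $(p-1)X$. For general $f$ it contains the set of \cite[\S9.2]{GHS}, so our counterexamples apply to that set too. The second set is that of \cite{BGK}.

We will study both sets by means of the modules $P_\mu=T((p-1)\eta+\mu)$, for $\mu$ dominant. A direct sum of such modules is said to be of \emph{Steinberg type}. We collect the known facts that we use.

\begin{theorem}\label{thm:tilting}
Let $P$ be of Steinberg type and let $\mu$ be dominant.
\begin{enumerate}
\item The module $P$ is projective over $\Gamma$. If $N$ is tilting then $P\otimes N$ is of Steinberg type.
\item We have $\ch P=\ch\St\cdot\sq P$ for an element $\sq P\in\Z[X]^W$ with nonnegative coefficients, called the Steinberg quotient. The weight $\mu$ occurs once in $\sq P_\mu$, and every weight of $\sq P_\mu$ is linked to $\mu$ and is $\leq\mu$.
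\item If $\mu\in X_1$, then the socle of $P_\mu$ over the Frobenius kernel $G_1$ is $L(\mu^\flat)$, and $P_{\mu+\varphi\zeta}\cong P_\mu\otimes T(\zeta)^\varphi$ for all dominant $\zeta$.
\item If $\mu\in X_1$, then $\xi$ occurs in $\sq P_\mu$ if and only if $\xi^+\uparrow\mu$.
\end{enumerate}
\end{theorem}

\begin{proof}
The modules of Steinberg type are the tilting modules that are projective over $G_1$ \cite[II.E.8]{Jan03}, and $P_\mu$ is a summand of $\St\otimes T(\mu)$. This gives (1). Part (2) follows from the filtration of $P$ by baby Verma modules \cite[II.11.4]{Jan03} and the linkage principle. Part (3) holds because $p\geq2n-2$; see \cite[II.11.11, II.E.9]{Jan03}. Part (4) is \cite[Theorem 1.3.1]{Sob}, which extends a theorem of Ye.
\end{proof}

Part (2) has two consequences. First, the terms of $\sq P$ linked to a given weight form the Steinberg quotient of a direct summand of $P$. Second, if $\mu$ is dominant and every weight of $\sq P$ linked to $\mu$ is $\leq\mu$, then the multiplicity of $P_\mu$ as a summand of $P$ is the coefficient of $e^\mu$ in $\sq P$.

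Let $\langle P,\theta\rangle$ be the number of weights of $\sq P$, counted with multiplicity, that restrict to $\theta$. Let $\widetilde P$ be the lift of the projective module $P|_\Gamma$ to characteristic zero. Since $\St\cdot R(S,\theta)=\Ind_S^\Gamma\theta$ as characters \cite[Proposition 7.3]{DL76}, we have
\begin{equation}\label{eq:pairing}
\big(\widetilde P,R(S,\theta)\big)_\Gamma=\langle P,\theta\rangle.
\end{equation}
If $(S,\theta)$ is maximally split and $\tau=\tau(S,\theta)$, this reads
\begin{equation}\label{eq:count}
\langle P,\theta\rangle=\dim\Hom_\Gamma(P,\overline V(\tau))=\sum_\sigma\dim\Hom_\Gamma(\sigma,P)\cdot[\overline V(\tau):\sigma],
\end{equation}
where $\sigma$ runs over the Serre weights.

The next lemma controls the socle of $P|_\Gamma$. It is a variant of the formula of Chastkofsky and Jantzen, and the proof uses the Lang map as in \cite{BNP}.

\begin{lemma}\label{lem:socle}
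Let $\nu\in X_1$.
\begin{enumerate}
\item Let $P$ be of Steinberg type and let $\zeta$ be small. If $P_{\nu+\varphi\zeta}^{\oplus c}$ is a summand of $P\otimes L(\zeta)$, then $\dim\Hom_\Gamma(F(\nu^\flat),P)\geq c$.
\item If $F(\lambda)$ is regular and $\nu\equiv\lambda+\eta$ modulo $(\varphi-1)X$, then $F(\nu^\flat)$ embeds in $P_{\lambda+\eta}$.
\item If $h_j(\nu)<p-1$ for all $j$, then every simple $\Gamma$-submodule of $P_\nu$ is isomorphic to $F(\nu^\flat)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $G$-modules $L$ and $P$ we have $\Hom_\Gamma(L,P)=\Hom_G(L,P\otimes A)$, where $A$ is the coordinate ring of $G/\Gamma$. The Lang map identifies $G/\Gamma$ with $G$, on which $g$ acts by $x\mapsto gx\varphi(g)^{-1}$. Matrix coefficients therefore embed $N\otimes(N^\varphi)^\vee$ in $A$ for every simple module $N$. Moreover $A$ has an exhaustive increasing filtration with graded pieces $H^0(\zeta)^\varphi\otimes H^0(-w_0\zeta)$, where $\zeta$ runs over the dominant weights \cite[II.4.20]{Jan03}.

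(1) Take $N=L(\zeta)=T(\zeta)$. Then $\Hom_G(L(\nu^\flat)\otimes N^\varphi,P\otimes N)$ injects into $\Hom_\Gamma(F(\nu^\flat),P)$. By Theorem \ref{thm:tilting}(3), each copy of $P_{\nu+\varphi\zeta}$ contains $L(\nu^\flat)\otimes N^\varphi$.

(2) Put $\mu=\lambda+\eta$ and write $\mu+\zeta=\nu+\varphi\zeta$ with $\zeta\in X$. Fix $i$ and let $z_j$ be the $i$th gap of $\zeta_j$. The gaps of $\mu$ lie in $[1,p-1]$, so $2-p\leq pz_{j+1}-z_j\leq p-1$ for all $j$. Choosing $z_{j+1}$ maximal, and then minimal, shows that every $z_j$ is $0$ or $1$. So $\zeta$ is small. By highest weights, $P_{\mu+\zeta}$ is a summand of $P_\mu\otimes L(\zeta)$, and (1) applies.

(3) Suppose that $F(\kappa)$ embeds in $P_\nu$, with $\kappa\in X_1$. The filtration gives a dominant $\zeta$ and a nonzero map of $G$-modules
\begin{equation*}
L(\kappa)\otimes H^0(-w_0\zeta)^\vee\longrightarrow P_\nu\otimes H^0(\zeta)^\varphi.
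\end{equation*}
The target has socle $L(\nu^\flat+\varphi\zeta)$ by Theorem \ref{thm:tilting}(3), so $\nu^\flat+\varphi\zeta\leq\kappa+\zeta$. We apply $h_j$, using $h_j(\kappa)\leq(n-1)(p-1)=h_j(\nu^\flat)+h_j(\nu)$, and obtain
\begin{equation*}
p\,h_{j+1}(\zeta)-h_j(\zeta)\leq h_j(\nu)<p-1.
\end{equation*}
Choosing $h_{j+1}(\zeta)$ maximal shows that $\zeta\in X^W$. The source of the map is then simple, so $\kappa=\nu^\flat+(\varphi-1)\zeta$.
\end{proof}

We can now compare the two recipes.

\begin{theorem}\label{thm:repair}
For every $\tau$, a regular weight $F(\lambda)$ lies in $\Wex(\tau)$ if and only if
\begin{equation*}
\Hom_\Gamma\big(T(\lambda+p\eta),\overline V(\tau)\big)\neq0.
\end{equation*}
Moreover $W^{?}(\tau)\subseteq\Wex(\tau)$.
\end{theorem}

\begin{proof}
Put $P=T(\lambda+p\eta)=P_{\lambda+\eta}$. By Theorem \ref{thm:tilting}(4), $F(\lambda)$ lies in $\Wex(\tau)$ if and only if $\langle P,\theta\rangle\neq0$ for some pair with $\tau(S,\theta)\cong\tau$. If this holds, then $\widetilde P$ shares a constituent with $R(S,\theta)$ by (\ref{eq:pairing}), and hence with $V(\tau)$. So the space of homomorphisms is nonzero. The converse follows from (\ref{eq:count}). Finally, if $F(\lambda)\in W^{?}(\tau)$, then Lemma \ref{lem:socle}(2) provides a nonzero term in the sum (\ref{eq:count}).
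\end{proof}

The following criterion is how we will show that this inclusion can be strict.

\begin{proposition}\label{prop:criterion}
Let $(S,\theta)$ be maximally split, let $\tau=\tau(S,\theta)$, and let $F(\lambda)$ be regular. Let $Q$ be a module of Steinberg type having $P_{\lambda+\eta}$ as a summand. Suppose that there are a dominant weight $\nu$ and a small weight $\zeta$ such that
\begin{enumerate}
\item $h_j(\nu)<p-1$ for all $j$, and some element of $W\nu$ restricts to $\theta$;
\item $\nu\not\equiv\lambda+\eta$ modulo $(\varphi-1)X$;
\item $P_{\nu+\varphi\zeta}$ occurs at least $\langle Q,\theta\rangle$ times as a summand of $Q\otimes L(\zeta)$.
\end{enumerate}
Then $F(\lambda)\notin W^{?}(\tau)$.
\end{proposition}

\begin{proof}
By (1) we have $\langle P_\nu,\theta\rangle\geq1$. So Lemma \ref{lem:socle}(3) and (\ref{eq:count}) show that $F(\nu^\flat)$ is a constituent of $\overline V(\tau)$. Now apply (\ref{eq:count}) to $Q$. By (3) and Lemma \ref{lem:socle}(1), the term $\sigma=F(\nu^\flat)$ is already at least $\langle Q,\theta\rangle$. All other terms therefore vanish.

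Let $\mu'\in X_1$ be congruent to $\lambda+\eta$ modulo $(\varphi-1)X$. Then $F(\mu'^\flat)$ embeds in $Q$ by Lemma \ref{lem:socle}(2), and it differs from $F(\nu^\flat)$ by (2). Hence it is not a constituent of $\overline V(\tau)$.
\end{proof}

\section{Weights missed by the recipe}\label{sec:missing}

We begin with a module for a single factor $\GL_n$ whose Steinberg quotient can be written down. Let $k\in\{1,2\}$ with $k<n$, and let $a\in\Z^n$ satisfy
\begin{equation*}
a_1=\cdots=a_k=1,\qquad0=a_{k+1}\geq\cdots\geq a_n\geq4-p.
\end{equation*}
Put $\mu(a)=(p,1,a_3,\ldots,a_n)$ if $k=1$, and $\mu(a)=(p+1,p,1,a_4,\ldots,a_n)$ if $k=2$. We will use repeatedly that the integers in $[4-p,2]$ are distinct modulo $p$.

\begin{proposition}\label{prop:block}
There is a $\GL_n$-module $Q_a$ of Steinberg type with
\begin{equation*}
\sq Q_a=\sum_{a'}\sum_b\#\{i:a'_i=1,\ b_i=0\}\;e^{a'+pb},
\end{equation*}
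where $a'$ runs over the distinct rearrangements of $a$, and $b$ over the elements of $\{0,1\}^n$ with $k$ ones. It has $P_{\mu(a)}$ as a summand. If $x\in\Z^n$ is linked to $a$ and $x^+\leq\mu(a)$, then $x$ occurs in $\sq Q_a$ and the gaps of $x^+$ are at most $p-1$.
\end{proposition}

\begin{proof}
Let $\varepsilon_1,\ldots,\varepsilon_n$ be the standard basis of $\Z^n$, and let $\beta=(p,\ldots,p,1,0,\ldots,0)$ have $k$ entries equal to $p$. A weight of $\sq P_\beta$ has entries in $[0,p]$, is linked to $\beta$ and has the same sum. It is therefore a rearrangement of $\beta$. So $\sq P_\beta$ is the sum of the $e^{\varepsilon_i+pb}$ over the pairs $(i,b)$ with $b_i=0$.

The weight $\gamma=a-\varepsilon_k$ is dominant. Let $Q_a$ be the summand of $P_\beta\otimes T(\gamma)$ cut out by the weights linked to $a$. If $\gamma'$ is a weight of $T(\gamma)$, then $\varepsilon_i+\gamma'$ has entries in $[4-p,2]$. Thus $\varepsilon_i+\gamma'+pb$ is linked to $a$ exactly when $\gamma'=a'-\varepsilon_i$ for a rearrangement $a'$ of $a$. For the Euclidean norm we have
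\begin{equation*}
\|a'-\varepsilon_i\|^2=\|\gamma\|^2+2(1-a'_i).
\end{equation*}
If $a'_i<1$, it follows that $a'-\varepsilon_i$ is not a weight of $T(\gamma)$. If $a'_i=1$, it is a rearrangement of $\gamma$ and has multiplicity one. This proves the formula. Comparing partial sums shows that all weights in the formula are $\leq\mu(a)$, and $\mu(a)$ occurs. So $P_{\mu(a)}$ is a summand.

Now let $x$ be as in the statement. Its entries lie in $[4-p,p+1]$, so $x=a'+pb$ with $b\in\{0,1\}^n$. Comparing sums shows that $b$ has $k$ ones. They cannot be in the positions of the ones of $a'$, since the $k$ largest entries of $x$ sum to less than $k(p+1)$. So $x$ occurs in $\sq Q_a$. The first $k$ entries of $x^+$ lie in $[4,p+1]$ and the others in $[4-p,1]$. The $k$th entry is at most $p$ and the next one equals $1$. This gives the bound on the gaps.
\end{proof}

Assume now that $(n-2)f\geq2$, that is, $2f+1<nf$. By a \emph{class} we mean a residue class modulo $f$. Choose integers $d_t\in[4-p,0]$ for $2f<t<nf$ such that
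\begin{itemize}
\item the $d_t$ in any one class are distinct;
\item $d_{2f+1}<0$, and no $d_t$ in the class of $2f+1$ equals $d_{2f+1}+1$.
\end{itemize}
For instance, take $d_{2f+1}=-n$, and give the other $d_t$ in each class the values $0,-1,-2,\ldots$ in order of decreasing $t$. If $(n-2)f\geq3$, this choice has $d_{nf-1}=0$. Define three words $\xi,a,\delta\in X$ by the following table.
\begin{equation*}
\begin{array}{c|ccccc}
 & 0\leq t<f & t=f & f<t\leq2f & t=2f+1 & 2f+1<t<nf\\ \hline
\xi(t) & 1 & p+1 & p & d_t & d_t\\
a(t) & 1 & 1 & 0 & d_t & d_t\\
\delta(t) & 1 & 1 & 1 & d_t+1 & d_t
\end{array}
\end{equation*}
We have $\sum\xi(t)p^t=\sum\delta(t)p^t$, so $\xi$ and $\delta$ restrict to the same character $\theta$ of $S=\F_{q^n}^\times$. Put $\tau=\tau(S,\theta)$, $\mu=\xi^+$ and $\lambda=\mu-\eta$.

\begin{theorem}\label{thm:main}
With this notation the following hold.
\begin{enumerate}
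\item Every $\bar\rho:G_K\to\GL_n(\fpbar)$ with $\bar\rho|_{I_K}\cong\tau$ is irreducible, and has a potentially diagonalizable crystalline lift with Hodge--Tate weights $\lambda+\eta$.
\item The weight $F(\lambda)$ is regular and does not lie in $W^{?}(\tau)$.
\item If $d_{nf-1}=0$, then every other constituent of $H^0(\lambda)|_\Gamma$ is regular and does not lie in $\Wex(\tau)$.
\end{enumerate}
\end{theorem}

\begin{proof}
The cyclic word $\delta$ is not constant and contains a single run of ones, so no nontrivial rotation fixes it. By Lemma \ref{lem:digits} below, the $n$ characters in $\tau$ are distinct. Thus $(S,\theta)$ is maximally split, and $\bar\rho$ is irreducible and induced from a character of $G_{\Q_{q^n}}$. We may lift that character to a crystalline character with Hodge--Tate weights $(\xi(t))_t$. Its induction has weights $\mu$, and it is potentially diagonalizable because it becomes a sum of characters over $\Q_{q^n}$. This proves (1).

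Put $k_0=2$, and $k_j=1$ for $j\neq0$ in $\Z/f$. Proposition \ref{prop:block} applies to $a_j^+$ with $k=k_j$, and $\mu(a_j^+)=\mu_j$. The gaps of $\mu$ lie in $[1,p-1]$, so $F(\lambda)$ is regular. We apply Proposition \ref{prop:criterion} with
\begin{equation*}
Q=\boxtimes_jQ_{a_j^+},\qquad\nu=\delta^+,\qquad\zeta_{j+1}=\varepsilon_1+\cdots+\varepsilon_{k_j}.
\end{equation*}
Its first condition holds because $h_j(\nu)\leq p-3$. For the second, note that the first entry of $\sum_{j=0}^{f-1}p^j(\mu_j-\nu_j)$ is $q$. For an element of $(\varphi-1)X$ the corresponding number is divisible by $q-1$.

For the third condition we use the following observation, in which $1_J$ is the indicator function of a subset $J\subseteq\Z/nf$.
\begin{quote}
$(*)$ We have $\delta-1_J\in Wa$ if and only if $J$ consists of $2f+1$ together with exactly one element of $[0,2f]$ from each class.
\end{quote}
Indeed, within a class, the number of $t\in J$ with $\delta(t)=c$ is the number of entries $\geq c$ in $\delta$ minus the number of entries $\geq c$ in $\delta-1_J$. So $\delta-1_J\in Wa$ exactly when these numbers are the same as for $J=[f+1,2f+1]$, which gives $a$ itself. The ones of $\delta$ occupy $[0,2f]$, and the value $\delta(2f+1)$ occurs only once in its class. This proves $(*)$.

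We first show that $\langle Q,\theta\rangle=2$. A weight of $\sq Q$ has the form $a'+pb$, where $a'\in Wa$ and $b$ is a word in $0$ and $1$ with $k_j$ ones in the class $j$. By Lemma \ref{lem:digits} it restricts to $\theta$ if and only if $a'(t)+b(t-1)=\delta(t)$ for all $t$. This says that $a'=\delta-1_J$, where $J=\{t:b(t-1)=1\}$. So the candidates correspond to the sets $J$ in $(*)$, and the coefficient attached to $J$ is
\begin{equation*}
\prod_{j\in\Z/f}\#\{t\in[0,2f]:t\equiv j\bmod f,\ t\notin J,\ t+1\notin J\}.
\end{equation*}
Suppose it is nonzero. Since $2f+1\in J$, the factor $j=0$ gives $t_0\in\{0,f\}$ with $t_0,t_0+1\notin J$. Each nonzero class contains only one element of $[0,2f]\setminus J$. The factors $j=1,\ldots,f-1$ therefore show in turn that $t_0+2,\ldots,t_0+f\notin J$. As $[0,2f]\setminus J$ has $f+1$ elements, it equals $[t_0,t_0+f]$. This leaves
\begin{equation}\label{eq:two}
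J=[f+1,2f+1]\qquad\text{and}\qquad J=[0,f-1]\cup\{2f+1\},
\end{equation}
and each has coefficient one.

We next show that $P_{\nu+\varphi\zeta}$ occurs twice in $Q\otimes L(\zeta)$. The weights of the Steinberg quotient of this module have the form $a'+c+pb$, with $a'$ and $b$ as before and $c\in W\zeta$. Such a weight is linked to $\nu$ only if $a'+c\in W\nu$, and then it is $\leq\nu+\varphi\zeta$. So the multiplicity we want is the coefficient of $e^{\nu+\varphi\zeta}$, which comes from the terms with $a'+c=\nu$ and $b_j=\varepsilon_1+\cdots+\varepsilon_{k_j}$. Now $\nu_j$ begins with exactly $k_j+1$ ones. By $(*)$, the vector $c_j$ has a single one among its first $k_j+1$ entries, and its remaining entries are determined. The coefficient of $a'_j+pb_j$ in $\sq Q_{a_j^+}$ is $1$ if this one is among the first $k_j$ entries, and $0$ otherwise. The multiplicity is therefore $\prod_jk_j=2$. Proposition \ref{prop:criterion} now gives (2).

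Finally suppose that $d_{nf-1}=0$. The first set in (\ref{eq:two}) corresponds to the weight $\xi$. The second corresponds to the word
\begin{equation*}
(\underbrace{p,\ldots,p}_{f-1},\,0,\,\underbrace{1,\ldots,1}_{f},\,p+1,\,d_{2f+1},\ldots,d_{nf-2},\,p).
\end{equation*}
Both lie in $W\mu$. Let $L(\lambda')$ be a composition factor of $H^0(\lambda)$ with $\lambda'\neq\lambda$, and put $\mu'=\lambda'+\eta$. Then $\mu'<\mu$, and $\mu'$ is linked to $\mu$. By Proposition \ref{prop:block} we have $\mu'\in X_1$, so $L(\lambda')|_\Gamma$ is a regular Serre weight. By the same proposition, every weight of $\sq P_{\mu'}$ occurs in $\sq Q$. None of these weights lies in $W\mu$, so $\langle P_{\mu'},\theta\rangle=0$. Part (3) follows from (\ref{eq:count}) and Theorem \ref{thm:repair}.
\end{proof}

Cuspidal cohomology of $\GL_n$ over $\Q$ exists only for essentially self-dual coefficients, so we also need a self-dual example. Let $f=1$ and $n=2m$. For $x\in\Z^n$ put $\ell(x)=x_1+\cdots+x_m$. For a $\GL_n$-module $P$, let $P^{\tp}$ be the sum of the weight spaces of $P$ on which $\ell$ is maximal. It is a module for $\GL_m\times\GL_m$, and its formation commutes with tensor products. This operation takes $L(\lambda)$, $H^0(\lambda)$ and $T(\lambda)$ to the corresponding modules for $\GL_m\times\GL_m$; see \cite[II.5.21]{Jan03} and \cite[Proposition 1.5]{Don93}.

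\begin{proposition}\label{prop:double}
Let $f=1$ and $n=2m$ with $m\geq5$. Put
\begin{equation*}
\xi=(1,p+1,p,-m,5-m,6-m,\ldots,0)+(m+1,\ldots,m+1)\in\Z^m
\end{equation*}
and $s=\sum_{t=0}^{m-1}\xi(t)p^t$. Let
\begin{equation*}
\tau=\bigoplus_{r=0}^{m-1}\big(\omega_m^{p^rs}\oplus\omega_m^{-p^rs}\big),\qquad\lambda=(\xi,-\xi)^+-\eta.
\end{equation*}
Then the $n$ characters in $\tau$ are distinct, $F(\lambda)$ is regular, and $F(\lambda)\notin W^{?}(\tau)$. Moreover $H^0(\lambda)^{\tp}\subseteq L(\lambda)$.
\end{proposition}

\begin{proof}
Take the objects $a,\delta,\mu,\nu,\zeta,\theta,Q$ of Theorem \ref{thm:main} and its proof for $\GL_m$, with $(d_3,\ldots,d_{m-1})=(-m,5-m,\ldots,0)$. Twist all of them except $\zeta$ by $\det^{m+1}$, keeping the same names. The entries of $a$ and $\delta$ now lie in $[1,m+2]$. For $x\in\Z^m$ write $\hat x=(x,-w_0x)\in\Z^n$. Then $\lambda+\eta=\hat\mu$ has gaps in $[1,p-1]$, so $F(\lambda)$ is regular. The rotations of $\delta$ and $-\delta$ are distinct, so the characters in $\tau$ are distinct by Lemma \ref{lem:digits}. Thus $\tau$ comes from the maximally split pair consisting of $\F_{p^m}^\times\times\F_{p^m}^\times$ and $\hat\theta=\theta\boxtimes\theta^{-1}$.

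Write $Q=\bigoplus_iP_{\gamma_i}$. The $\gamma_i$ have entries in $[1,p+m+2]$ and have the same sum. Put
\begin{equation*}
\widehat Q=\bigoplus_{i,i'}P_{(\gamma_i,-w_0\gamma_{i'})}.
\end{equation*}
This has $P_{\hat\mu}$ as a summand. The modules $\widehat Q^{\tp}$ and $\St^{\tp}$ are the twists of $Q\boxtimes Q^\vee$ and $\St\boxtimes\St^\vee$ by one and the same character. So the terms of $\sq\widehat Q$ on which $\ell$ takes its maximal value $\ell(\hat\mu)$ form the exterior product of $\sq Q$ with its dual.

We apply Proposition \ref{prop:criterion} to $\widehat Q$, $\hat\nu$ and the small weight $\hat\zeta$. Its first condition holds because $h_0(\hat\nu)=n+4<p-1$. The second holds because the first entries of $\hat\mu$ and $\hat\nu$ differ by $p$. The module $(\widehat Q\otimes L(\hat\zeta))^{\tp}$ is a twist of $(Q\otimes L(\zeta))\boxtimes(Q\otimes L(\zeta))^\vee$, so it has four summands isomorphic to $P_{\hat\nu+p\hat\zeta}^{\tp}$. By Krull--Schmidt, $P_{\hat\nu+p\hat\zeta}$ occurs four times in $\widehat Q\otimes L(\hat\zeta)$.

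It remains to show that $\langle\widehat Q,\hat\theta\rangle=4$. A weight $x$ of $\sq\widehat Q$ is linked to $\hat a$ and has entries of absolute value at most $p+m+2$. So $x=a'+pb$, where $a'$ is a rearrangement of $\hat a$ and $b\in\{-1,0,1\}^n$. Suppose that $x$ restricts to $\hat\theta$. Applying Lemma \ref{lem:digits} to the first $m$ coordinates gives $a'(t)+b(t-1)=\delta(t)$ for $t\in\Z/m$. Summing over $t$, we get $\ell(a')+\ell(b)=\ell(\hat a)+2$. Since $\ell(a')\leq\ell(\hat a)$, it follows that
\begin{equation*}
\ell(x)=\ell(\hat a)+2p+(p-1)\big(\ell(\hat a)-\ell(a')\big)\geq\ell(\hat a)+2p=\ell(\hat\mu).
\end{equation*}
So only the terms with $\ell$ maximal contribute, and $\langle\widehat Q,\hat\theta\rangle=\langle Q,\theta\rangle^2=4$. This proves that $F(\lambda)\notin W^{?}(\tau)$.

For the last assertion it suffices to show that $H^0(\lambda)^{\tp}$ is simple. By the linkage principle and duality, it is enough to show that $\mu$ is the only strictly dominant weight $\leq\mu$ that is linked to $\mu$. By Proposition \ref{prop:block}, such a weight is $a'+pb$ with exactly two ones in $b$. The values $m+2$ and $m+1$ each occur twice in $a$. For the entries to be distinct, $b$ must select one of each, and this gives $\mu$.
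\end{proof}

Both proofs relied on the following uniqueness statement for digits.

\begin{lemma}\label{lem:digits}
If $\alpha_0,\ldots,\alpha_{d-1}$ are integers of absolute value at most $p-2$ and $\sum\alpha_tp^t\equiv0$ modulo $p^d-1$, then every $\alpha_t$ is zero.
\end{lemma}

\begin{proof}
The sum has absolute value less than $p^d-1$, so it vanishes. The first nonzero $\alpha_t$ would then be divisible by $p$.
\end{proof}

\begin{remark}\label{rem:range}
The hypothesis $(n-2)f\geq2$ leaves out only $n=2$ and $\GL_3(\Q_p)$. These are the cases in which the recipe was compared with other explicit conjectures for non-generic $\tau$; see \cite[\S7, \S11]{Her09} and \cite[\S8.2]{GHS}. The words $\delta$ have a repeated digit in every class, so the examples are not generic and do not conflict with the theorems quoted in the introduction.
\end{remark}

\section{Applications}\label{sec:applications}

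We now show that the missing weights are modular, first on definite unitary groups and then on $\GL_n$ over $\Q$.

Let $F$ be an imaginary CM field with maximal totally real subfield $F^+$. Assume that $F/F^+$ is unramified at all finite places and that $4$ divides $[F^+:\Q]$. Assume also that every place $v|p$ of $F^+$ splits in $F$ and satisfies $F_v^+\cong K$, and choose a place $\tilde v$ of $F$ above each such $v$. For an irreducible $\bar r:G_F\to\GL_n(\fpbar)$, let $W(\bar r)$ be the set of weights $\bigotimes_{v|p}F(\lambda_v)$ in which $\bar r$ is modular on the definite unitary group of rank $n$ that is quasi-split at all finite places, as in \cite[\S2]{BLGG}.

We call $\bar r$ \emph{suitable} if it is ramified only at places split over $F^+$, the group $\bar r(G_{F(\zeta_p)})$ is adequate, and $\bar r$ comes from a regular algebraic conjugate self-dual cuspidal representation of level prime to $p$ whose Galois representation is potentially diagonalizable above $p$. We use the following results.
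\begin{enumerate}
\item[(a)] Suppose that $\bar r$ is suitable and that each $\bar r|_{G_{F_{\tilde v}}}$ has a potentially diagonalizable crystalline lift with weights $\lambda_v+\eta$, where $\lambda_v\in X_1$. Then $W(\bar r)$ contains a constituent of $\bigotimes_vH^0(\lambda_v)|_\Gamma$ \cite[Theorem 4.1.9]{BLGG}.
\item[(b)] If $\bigotimes_vF(\lambda_v)\in W(\bar r)$, then each $\bar r|_{G_{F_{\tilde v}}}$ has a crystalline lift with weights $\lambda_v+\eta$ \cite[\S4.1]{BLGG}.
\item[(c)] If a semisimple $\bar\rho$ has a crystalline lift with weights $\lambda+\eta$, where $\lambda\in X_1$, then $F(\lambda)\in\Wex(\bar\rho|_{I_K})$. This follows from the main theorem of \cite{BGK}.
\end{enumerate}

\begin{theorem}\label{thm:unitary}
Suppose that $(n-2)f\geq3$, and let $\tau$ and $\lambda$ be as in Theorem \ref{thm:main} with $d_{nf-1}=0$. There exist a field $F$ as above and a suitable $\bar r$ with $\bar r|_{I_{F_{\tilde v}}}\cong\tau$ for all $v|p$. Every such $\bar r$ is modular of the regular weight $\bigotimes_{v|p}F(\lambda)$, although $F(\lambda)\notin W^{?}(\tau)$.
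\end{theorem}

\begin{proof}
The construction of \cite[Appendix A]{EG14}, applied to the lift in Theorem \ref{thm:main}(1), produces $F$ and $\bar r$. For any such $\bar r$, statement (a) gives a modular weight whose factors are constituents of $H^0(\lambda)|_\Gamma$. By (b) and (c) these factors lie in $\Wex(\tau)$. Theorem \ref{thm:main}(3) shows that they all equal $F(\lambda)$.
\end{proof}

Statement (c) serves only to identify the weight. By Theorems \ref{thm:repair} and \ref{thm:main}, every constituent of $H^0(\lambda)|_\Gamma$ is regular and lies outside $W^{?}(\tau)$, so (a) alone shows that weight elimination fails.

We turn to the setting of \cite[\S6]{Her09}. Let $\Gamma_1(N)\subseteq\SL_n(\Z)$ be the usual congruence subgroup. For a prime $l\nmid N$, let $T_{l,i}$ be the Hecke operator attached to the diagonal matrix with $i$ entries equal to $l$ and the others equal to $1$. The \emph{Hecke polynomial} at $l$ of an eigenclass with eigenvalues $a_{l,i}$ is
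\begin{equation*}
\sum_{i=0}^n(-1)^il^{i(i-1)/2}a_{l,i}Y^i.
\end{equation*}
A representation $\bar r:G_{\Q}\to\GL_n(\fpbar)$ is \emph{modular of weight} $F(\lambda)$ if, for some $N$ prime to $p$, there is an eigenclass in $H^*(\Gamma_1(N),F(\lambda))$ whose Hecke polynomial at each $l\nmid Np$ is $\det(1-\bar r(\mathrm{Fr}_l)Y)$. Here $\mathrm{Fr}_l$ is an arithmetic Frobenius element.

\begin{theorem}\label{thm:Q}
Let $n\geq10$ be even and let $p\geq2n+5$. There is an irreducible odd representation $\bar r:G_{\Q}\to\GL_n(\fpbar)$, tamely ramified at $p$, which is modular of a regular weight not in $W^{?}(\bar r|_{I_p})$. In particular, Conjecture 1.1 of \cite{Her09} is false.
\end{theorem}

\begin{proof}
We construct a class by automorphic induction, as Herzig did in \cite[\S10]{Her09} to obtain evidence for the conjecture. We then determine its weight by Hida's argument with an ordinary Hecke operator.

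Let $n=2m$ and take $\xi,s,\tau,\lambda$ from Proposition \ref{prop:double}. Fix embeddings of $\overline\Q$ in $\mathbb{C}$ and in $\overline\Q_p$. Let $E$ be the compositum of an imaginary quadratic field $E_0$ in which $p$ splits and a totally real cyclic field of degree $m$ in which $p$ is inert. Let $\mathfrak p$ be the prime of $E$ determined by the $p$-adic embedding, so that $p=\mathfrak p\bar{\mathfrak p}$, and let $\sigma\in\mathrm{Gal}(E/E_0)$ be its Frobenius. The homomorphism
\begin{equation*}
x\longmapsto\prod_{t=0}^{m-1}\sigma^t(x/\bar x)^{\xi(t)}
\end{equation*}
on $E^\times$ takes units to roots of unity. By Chevalley's theorem it is trivial on the units congruent to $1$ modulo some ideal prime to $p$. It is therefore the infinity type of an algebraic Hecke character $\chi$ of conductor prime to $p$, which we view as a function on ideals.

Let $\psi$ be the $p$-adic character of $G_E$ with $\psi(\mathrm{Fr}_{\mathfrak l})=\chi(\mathfrak l)$, and put $\bar r=\Ind_{G_E}^{G_\Q}\bar\psi$. The character $\psi$ is crystalline at $\mathfrak p$ with weights $\xi$, and at $\bar{\mathfrak p}$ with weights $-\xi$. So $\bar r|_{I_p}\cong\tau$. The conjugates of $\bar\psi$ are distinct already on $I_p$, so $\bar r$ is irreducible. Complex conjugation lies outside the normal subgroup $G_E$ and hence has trace zero, so $\bar r$ is odd.

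The $n$ integers $\pm\xi(t)$ are distinct. Automorphic induction along the cyclic extensions $E/E_0$ and $E_0/\Q$ \cite{AC89,Hen12} therefore gives a cuspidal representation of $\GL_n$ over $\Q$, which is regular algebraic after the usual half-integral twist. Its conductor $N$ is prime to $p$. By \cite[Lemme 3.14]{Clo90} and the injectivity of cuspidal cohomology, it contributes an eigenclass to the cohomology of $\Gamma_1(N)$ with coefficients in the characteristic zero representation of highest weight $\lambda$ (compare \cite[\S10]{Her09}). The Hecke polynomial of this class at each $l\nmid N$, including $l=p$, is $\prod_{\mathfrak l|l}(1-\chi(\mathfrak l)Y^{\deg\mathfrak l})$.

At $p$ this polynomial is $(1-\chi(\mathfrak p)Y^m)(1-\chi(\bar{\mathfrak p})Y^m)$. The $p$-adic valuations of $\chi(\mathfrak p)$ and $\chi(\bar{\mathfrak p})$ are $\sum\xi(t)$ and $-\sum\xi(t)$ respectively. So $a_{p,m}$ has valuation
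\begin{equation*}
e=-\sum_t\xi(t)-\frac{m(m-1)}{2}=\lambda_{m+1}+\cdots+\lambda_n.
\end{equation*}

Let $M$ be the dual Weyl module of highest weight $\lambda$ over the ring of integers of a large finite extension of $\Q_p$. Let $u=\diag(1,\ldots,1,p,\ldots,p)$, with $m$ entries equal to $p$. The operator $p^{-e}u$ preserves $M$, and it reduces to the projection of $H^0(\lambda)$ onto $H^0(\lambda)^{\tp}$. By Proposition \ref{prop:double}, the image of this projection lies in $L(\lambda)$. The double coset defining $T_{p,m}$ is contained in $\GL_n(\Z_p)\,u\,\GL_n(\Z_p)$. Hence $U=p^{-e}T_{p,m}$ acts compatibly on the cohomology of $\Gamma_1(N)$ with coefficients in each of
\begin{equation*}
M,\qquad H^0(\lambda),\qquad L(\lambda),\qquad H^0(\lambda)/L(\lambda),
\end{equation*}
and it acts as zero for the last of these.

Our eigenclass determines a maximal ideal $\mathfrak m$ of residue characteristic $p$ in the commutative algebra generated by $U$ and the $T_{l,i}$ with $l\nmid Np$. Its $U$-eigenvalue is a unit, so $U\notin\mathfrak m$. Each cohomology group of $M$ is finitely generated, so $H^*(\Gamma_1(N),H^0(\lambda))_{\mathfrak m}\neq0$ by Nakayama's lemma. The cohomology of $H^0(\lambda)/L(\lambda)$ vanishes after localizing at $\mathfrak m$. It follows that $H^*(\Gamma_1(N),F(\lambda))_{\mathfrak m}\neq0$, so $\bar r$ is modular of weight $F(\lambda)$. By Proposition \ref{prop:double}, this weight is regular and does not lie in $W^{?}(\tau)$.
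\end{proof}

\begin{remark}
For $(n,f)=(4,1)$ and $(3,2)$, Theorem \ref{thm:main} shows that Herzig's recipe is incompatible with the conjectures of \cite{GHS} and \cite{BGK}, which predict that $F(\lambda)$ is modular. We have not proved modularity in these two cases, because the condition $d_{nf-1}=0$ cannot be met. We also leave open Herzig's conjecture over $\Q$ in the dimensions $n\geq3$ not covered by Theorem \ref{thm:Q}. Our examples do not affect the other half of the conjecture, that every weight in $W^{?}(\tau)$ is modular. By Theorem \ref{thm:repair}, that half would follow from the conjecture of \cite{BGK}.
\end{remark}

\begin{thebibliography}{LLHLM23}

\bibitem[AC89]{AC89} J.~Arthur and L.~Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Stud. 120, Princeton University Press, 1989.

\bibitem[BGK26]{BGK} B.~Bhatt, T.~Gee and M.~Kisin, \emph{Reduction modulo $p$ of crystalline Galois representations via $\mu_p$-equivariance}, arXiv:2607.08660.

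\bibitem[BLGG18]{BLGG} T.~Barnet-Lamb, T.~Gee and D.~Geraghty, \emph{Serre weights for $U(n)$}, J. Reine Angew. Math. 735 (2018).

\bibitem[BLHL26]{BLL} R.~Bartlett, B.~V.~Le Hung and B.~Levin, \emph{Resolutions of spaces of crystalline representations and modularity}, with an appendix by A.~Dotto, arXiv:2604.17466.

\bibitem[BNP12]{BNP} C.~Bendel, D.~Nakano and C.~Pillen, \emph{On the vanishing ranges for the cohomology of finite groups of Lie type}, Int. Math. Res. Not. (2012).

\bibitem[Cha81]{Cha81} L.~Chastkofsky, \emph{Projective characters for finite Chevalley groups}, J. Algebra 69 (1981).

\bibitem[Clo90]{Clo90} L.~Clozel, \emph{Motifs et formes automorphes: applications du principe de fonctorialit\'e}, in Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.

\bibitem[DL76]{DL76} P.~Deligne and G.~Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976).

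\bibitem[Don93]{Don93} S.~Donkin, \emph{On tilting modules for algebraic groups}, Math. Z. 212 (1993).

\bibitem[EG14]{EG14} M.~Emerton and T.~Gee, \emph{A geometric perspective on the Breuil--M\'ezard conjecture}, J. Inst. Math. Jussieu 13 (2014).

\bibitem[EGH13]{EGH13} M.~Emerton, T.~Gee and F.~Herzig, \emph{Weight cycling and Serre-type conjectures for unitary groups}, Duke Math. J. 162 (2013).

\bibitem[Enn17]{Enn} J.~Enns, \emph{On weight elimination for $\GL_n(\Q_{p^f})$}, arXiv preprint, November 2017.

\bibitem[GHS18]{GHS} T.~Gee, F.~Herzig and D.~Savitt, \emph{General Serre weight conjectures}, J. Eur. Math. Soc. 20 (2018).

\bibitem[Gre55]{Gre55} J.~A.~Green, \emph{The characters of the finite general linear groups}, Trans. Amer. Math. Soc. 80 (1955).

\bibitem[Hen12]{Hen12} G.~Henniart, \emph{Induction automorphe globale pour les corps de nombres}, Bull. Soc. Math. France 140 (2012).

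\bibitem[Her09]{Her09} F.~Herzig, \emph{The weight in a Serre-type conjecture for tame $n$-dimensional Galois representations}, Duke Math. J. 149 (2009).

\bibitem[Jan81]{Jan81} J.~C.~Jantzen, \emph{Zur Reduktion modulo $p$ der Charaktere von Deligne und Lusztig}, J. Algebra 70 (1981).

\bibitem[Jan03]{Jan03} J.~C.~Jantzen, \emph{Representations of algebraic groups}, second edition, American Mathematical Society, 2003.

\bibitem[LLHL19]{LLHL} D.~Le, B.~V.~Le Hung and B.~Levin, \emph{Weight elimination in Serre-type conjectures}, Duke Math. J. 168 (2019).

\bibitem[LLHLM23]{LLHLM} D.~Le, B.~V.~Le Hung, B.~Levin and S.~Morra, \emph{Local models for Galois deformation rings and applications}, Invent. Math. 231 (2023).

\bibitem[Sob19]{Sob} P.~Sobaje, \emph{The Steinberg quotient of a tilting character}, arXiv:1912.11132.

\end{thebibliography}

\end{document}
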